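\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}\def\HH{\mathbb{H}}\def\LL{\mathbb{L}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}\def\cN{\mathcal{N}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator*{\colim}{colim}
\title{Bounded rigidity and foliations with contractible leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the bounded Borel conjecture for all metric spaces of bounded geometry: the bounded assembly map is an isomorphism in L-theory, and in K-theory it is bijective in non-positive degrees and surjective in degree one. Hence every uniformly contractible manifold of bounded geometry and dimension at least five is boundedly rigid. We then apply the theorem to the adiabatic metrics of a foliation. A leafwise homotopy equivalence of closed oriented manifolds is simple if the leaves are simply connected. In dimension at least five it is homotopic to a homeomorphism if the leaves are contractible. No hypothesis is made on the curvature of the leaves or on the transverse dynamics.
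\end{abstract}

Mathematical Subjects: 57R67, 57R30, 19J25, 51F30

\section*{Introduction}

Secondary invariants measure how far a homotopy equivalence is from a homeomorphism. In \cite{Z} Zenobi attaches such invariants to homotopy equivalences of Lie groupoids, by means of the adiabatic deformation, and asks whether one can tell apart the foliations which are homotopy equivalent to a given one. For a foliation with one leaf, the basic expectation is that an aspherical manifold is determined by its homotopy type. This paper is about the corresponding rigidity problem for foliations, and about the problem in coarse geometry which lies behind it.

The framework is an exact sequence
\begin{equation}\label{intro}
\cdots\longrightarrow H_j\xrightarrow{\ \alpha\ }L_j\longrightarrow S_j\longrightarrow H_{j-1}\longrightarrow\cdots .
\end{equation}
There are three kinds of classes:
\begin{itemize}
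\item a map of manifolds has a local invariant in the homology group $H_*$;
\item the assembly map $\alpha$ sends it to a primary invariant, the surgery obstruction;
\item if the map is a homotopy equivalence, the primary invariant vanishes and the local one lifts to a secondary invariant in $S_*$.
\end{itemize}
Rigidity follows if $S_*=0$. We prove this when $L_*$ is the L-theory of matrices of bounded propagation.

\subsubsection*{The bounded assembly map}

A metric space $X$ has \emph{bounded geometry} if, for each $r$, its balls of radius $r$ have uniformly bounded cardinality. Infinite distances are allowed. Let $P_r(X)$ be the Rips complex, and let $\cC(X)$ be the category of locally finite free abelian groups over $X$, with morphisms of bounded propagation. Let $\mathbb K$ and $\LL$ be the non-connective K-theory and the periodic quadratic L-theory spectra of $\ZZ$.

\begin{thmintro}\label{A}
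Let $X$ be a metric space of bounded geometry. The bounded assembly map
\[
\colim_r H^{lf}_j(P_r(X);\LL)\longrightarrow L_j^{\langle-\infty\rangle}(\cC(X))
\]
is bijective for all $j$. The bounded assembly map
\[
\colim_r H^{lf}_j(P_r(X);\mathbb K)\longrightarrow K_j(\cC(X))
\]
is bijective for $j\le0$ and surjective for $j=1$.
\end{thmintro}

This is the bounded Borel conjecture. It was proved for spaces of finite decomposition complexity by Guentner, Tessera and Yu \cite{GTY}, following work on finite asymptotic dimension \cite{CFY}. Their hypothesis excludes expanders. Theorem \ref{A} covers these, and $X$ need not be related to any group. The $C^*$-algebraic analogue is false \cite{HLS}, and rigidity can fail without bounded geometry \cite{DFW}.

A complete Riemannian manifold is \emph{uniformly contractible} if for every $r$ there is $R$ such that each $r$-ball contracts in the concentric $R$-ball. We say that it has bounded geometry if a maximal $1$-separated subset does.

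\begin{thmintro}\label{B}
Let $N$ be a uniformly contractible manifold of bounded geometry, with $\dim N\geq5$. Every bounded homotopy equivalence from a topological manifold to $N$ is boundedly homotopic to a homeomorphism.
\end{thmintro}

\subsubsection*{Foliations}

A map $f\colon(M',\mathcal F')\to(M,\mathcal F)$ of smooth foliated manifolds is a \emph{leafwise homotopy equivalence} if $f$ and a homotopy inverse send leaves into leaves, and the two homotopies move points along leaves. The homotopy equivalences of foliation groupoids in \cite{Z} give such maps.

\begin{thmintro}\label{C}
Let $f\colon(M',\mathcal F')\to(M,\mathcal F)$ be a leafwise homotopy equivalence of closed connected oriented manifolds of dimension $n$, and put $\pi=\pi_1(M)$.
\begin{enumerate}
\item If the leaves of $\mathcal F$ are simply connected, then $f$ is a simple homotopy equivalence. If moreover $n\geq5$, its structure invariant maps to zero in the periodic algebraic structure group of $B\pi$.
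\item If the leaves of $\mathcal F$ are contractible and $n\geq 5$, then $f$ is homotopic to a homeomorphism.
\end{enumerate}
\end{thmintro}

The manifold $M$ need not be aspherical, and $\pi$ may have torsion. The study of such maps goes back to Baum and Connes \cite{BC}, who proved the invariance of rational Pontrjagin classes for negatively curved leaves. For one-dimensional leaves the first statement belongs to the foliated control theory of Farrell and Jones \cite{FJ}.

We pass from Theorem \ref{A} to Theorem \ref{C} by stretching the metric of $M$ transversally. These adiabatic metrics have uniformly bounded geometry, and $f$ is uniformly bounded for all of them. This way of turning a foliation into a coarse space is due to Roe \cite{Roe}.

The homeomorphism in Theorem \ref{C} is not claimed to preserve leaves. We do not treat leaves with non-trivial fundamental group, nor higher K-theory.

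\subsubsection*{Paths in place of geodesics}

The plan of the proof is that of Farrell and Jones, in the form given to it by Bartels, L\"uck and Reich \cite{BLR,BL}. One transfers a class to a flow space, and then maps the flow space to a complex of bounded dimension in such a way that the flow becomes slow. The obstruction category, the transfer for homotopy actions and the multiplicative hyperbolic form are all adapted from these papers.

A general space has no geodesic flow, so we use the shift on the space of \emph{all} paths of bounded speed. This space has infinite dimension, and the known constructions of long and thin covers \cite{KR} do not apply. What we need are \emph{markers}, that is, a continuous and shift-invariant choice of sparse times along a path. Markers do not exist for general dynamical systems \cite{TTY}. We construct them on every path which travels far enough. The main point is that, after smoothing, the paths of duration $T$ have entropy $O(T)$ at a precision which can be made arbitrarily fine. A random projection then turns each travelling path into a non-constant signal of very small bandwidth, and such a signal yields markers.

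The smoothing goes back to Gromov \cite{Gr}. We understand that a related gain for chains with short steps is used in the recent work \cite{OA} on the Bass conjecture. Markers, small entropy and band-limited signals are tools of mean dimension theory \cite{Li,GT}.

\tableofcontents

\section{Bounded categories}

\subsection{Basics}

Let $\cA$ be a small additive category, with an involution when L-theory is considered. We write $\HH_*$ for either non-connective K-theory or $L_*^{\langle-\infty\rangle}$. We use the following facts; see \cite{CP} and \cite[\S5]{BL}.
\begin{itemize}
\item $\HH_*$ is invariant under equivalences and idempotent completion, and commutes with filtered colimits.
\item $\HH_*$ vanishes on a category with an Eilenberg swindle.
\item A Karoubi filtration induces a long exact sequence in $\HH_*$.
\end{itemize}

\begin{definition}
Let $X$ have bounded geometry and let $r\geq 0$. An object of $\cO_r$ is a family of objects $A_\iota$ of $\cA$ with \emph{positions} $u_\iota\colon X\to[0,\infty)$ such that:
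\begin{itemize}
\item $\|u_\iota\|_1\geq1$ and $\supp u_\iota$ has diameter at most $r$;
\item for each $x$ and $t$, only finitely many $\iota$ satisfy $u_\iota(x)>0$ and $\|u_\iota\|_1\le t$.
\end{itemize}
A morphism is a matrix $(a_{\iota\iota'})$ over $\cA$ such that $\|u_\iota-u_{\iota'}\|_1$ and $d(\supp u_\iota,\supp u_{\iota'})$ are bounded on the set of its non-zero entries. The \emph{obstruction category} is $\cO=\cO(X;\cA)=\bigcup_r\cO_r$.
\end{definition}

The positions range over the open cone of $P_r(X)$. The objects on which $\|u_\iota\|_1$ is bounded form a Karoubi filtration of $\cO_r$, equivalent to the bounded category $\cC(X;\cA)$. Let $\mathcal D_r$ be the quotient. The boundary map
\[
\HH_{j+1}(\mathcal D_r)\longrightarrow\HH_j(\cC(X;\cA))
\]
is the usual description of bounded assembly as a map which forgets control; see \cite{PW}, \cite[Appendix C]{R1} and \cite{WW}. For $\cA$ the category of finitely generated free abelian groups, its source is the locally finite homology of $P_r(X)$. Recall that this follows by induction over the finitely many skeleta, from the Mayer--Vietoris sequence and the compatibility of $\HH_*$ with products of copies of $\cA$ \cite{Ca,CP}. Thus Theorem \ref{A} follows from the next statement.

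\begin{theorem}\label{vanish}
For all $X$ of bounded geometry and all $\cA$, we have $K_j(\cO)=0$ for $j\le1$ and $L_j^{\langle-\infty\rangle}(\cO)=0$ for all $j$.
\end{theorem}

\begin{remark}\label{shift}
It suffices to prove, for all $\cA$, that $K_1(\cO)=0$ and $L_0^{\langle-\infty\rangle}(\cO)=0$. Indeed, decompose $\ZZ$ into two half-lines. Morphisms of $\cO$ have finite rows and columns, so $\cO(X;-)$ preserves the two resulting Karoubi filtrations. It also preserves the swindles on the half-lines. Hence
\[
\HH_j(\cO(X;\cA))\cong\HH_{j+1}\big(\cO(X;\cC(\ZZ;\cA))\big),
\]
and L-theory is $4$-periodic.
\end{remark}

For every $\iota$ we fix an \emph{anchor} $x_\iota\in\supp u_\iota$. The \emph{propagation} of a morphism is the supremum of $d(x_\iota,x_{\iota'})$ over its non-zero entries.

\begin{remark}\label{swindle}
Suppose that points $v_\iota\in X$ are given, at bounded distance from the anchors. Consider morphisms whose entries vanish unless $v_\iota=v_{\iota'}$. For these there is an Eilenberg swindle: replace $A_\iota$ by copies of itself at the positions $u_\iota+i\delta_{v_\iota}$, for $i=0,1,2,\dots$. It is compatible with the involution. In particular, automorphisms of propagation zero have trivial class in $K_1(\cO)$.
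\end{remark}

\subsection{Squeezing at two levels}

A \emph{label} is a pair $f=(f^1,f^2)$ of finitely supported functions $X\to[0,1]$. It is of \emph{type} $(N,N')$ if
\begin{equation}\label{type}
|\supp f^1|\le N,\qquad|\supp f^2|\le N',\qquad
\|f^1\|_\infty\geq\tfrac1N\ \text{ or }\ \|f^2\|_\infty\geq\tfrac1{N'} .
\end{equation}
A \emph{labelled object} is an object of $\cO$ with a label $f_\iota$ for each $\iota$, supported within a bounded distance of $x_\iota$. For a morphism $a$ of labelled objects put
\[
s^i(a)=\sup\{\|f^i_\iota-f^i_{\iota'}\|_\infty\ :\ a_{\iota\iota'}\neq0\},\qquad i=1,2 .
\]
These sizes are subadditive under composition. They do not increase under sums and duals.

A \emph{representative} of a class in $K_1(\cO)$ is an automorphism; its \emph{structure maps} are the automorphism and its inverse. A representative of a class in $L^{\langle-\infty\rangle}_0(\cO)$ is a non-singular quadratic form on the image of an idempotent; its structure maps are the idempotent, the form and the inverse of its symmetrization.

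\begin{proposition}\label{squeeze}
Let $z$ be a class in $K_1(\cO)$ or $L_0^{\langle-\infty\rangle}(\cO)$. Suppose that there are constants $C,N,N_1,N_2,\dots$ with the following property. For all $n,m\geq1$ the class $z$ has a representative on a labelled object, with labels of type $(N,N_n)$, whose structure maps satisfy $s^1\le C/n$ and $s^2\le C/m$. Then $z=0$.
\end{proposition}

\begin{proof}
Say that a property holds for \emph{almost all} $(n,m)$ if, for all large $n$, it holds for all large $m$. This defines a filter.

Let $\cE$ be the following category. Its objects are families, indexed by $(n,m)$, of labelled objects with labels of type $(N,N_n)$. Its morphisms are the families such that $s^1\to0$ along the filter, and $s^2\to0$ as $m\to\infty$ for each large $n$. Families which agree for almost all $(n,m)$ are identified.

Since $\HH_*$ commutes with filtered colimits, evaluation defines a homomorphism from $\HH_*(\cE)$ to the product of copies of $\HH_*(\cO)$, reduced modulo the filter. Our representatives define a class whose image is the constant family $z$. So it suffices to show that this homomorphism is zero.

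\emph{Step 1.} Arrange the values of $f^1$ in decreasing order, and let $\omega_j(f^1)$ be the $j$-th value minus the $(j+1)$-st. Each $\omega_j$ is $2$-Lipschitz, and $\|f^1\|_\infty=\omega_1+\dots+\omega_N$. Put $c=1/(2N^2)$. Let $\cE_j\subset\cE$ be the full subcategory of the objects with
\[
\limsup\ \sup_\iota\omega_i(f^1_\iota)\le c\qquad\text{for all } i\le j ,
\]
the limit being taken along the filter. Thus $\cE_0=\cE$.

The inclusion $\cE_j\subset\cE_{j-1}$ is a Karoubi filtration. The required decompositions split off the summands with $\omega_j\le c+\delta_{n,m}$, for families $\delta_{n,m}\geq 0$ tending to zero.

Let $\cE_j^+\subset\cE_{j-1}^+$ be the full subcategories of the objects all of whose labels satisfy $\omega_j\geq c$. This is again a Karoubi filtration. The functor $\cE^+_{j-1}/\cE^+_j\to\cE_{j-1}/\cE_j$ is an equivalence, because the summands with $\omega_j<c$ form an object of $\cE_j$.

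For a label with $\omega_j\geq c$, let $\sigma\subset\supp f^1$ be the set of the $j$ points where $f^1$ is largest. Two such labels whose first components are at distance less than $c/2$ have the same $\sigma$. Choose a point $v(\sigma)$ in each $\sigma$. Remark \ref{swindle}, applied without changing the labels, gives Eilenberg swindles on $\cE^+_{j-1}$ and $\cE^+_j$. Hence $\HH_*(\cE_j)\cong\HH_*(\cE_{j-1})$, and so $\HH_*(\cE_N)\cong\HH_*(\cE)$.

\emph{Step 2.} For an object of $\cE_N$ and almost all $(n,m)$, every label has $\|f^1\|_\infty<1/N$. By \eqref{type} it has $\|f^2\|_\infty\geq1/N_n$.

Let $\cE^{(n)}$ be the category of sequences, indexed by $m$, of objects labelled by functions $f^2$ with $|\supp f^2|\le N_n$ and $\|f^2\|_\infty\geq1/N_n$. Its morphisms are the germs at $m=\infty$ of sequences with $s^2\to0$. The category $\cE_N$ is a filtered colimit, over $n_0$, of categories of families indexed by $n\geq n_0$ whose $n$-th row lies in $\cE^{(n)}$. A class in $\HH_*(\cE_N)$ comes from one of these.

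Now repeat Step 1 for $\cE^{(n)}$, with $f^2$ and $N_n$ in place of $f^1$ and $N$. The last subcategory is zero, so $\HH_*(\cE^{(n)})=0$. Hence, for each $n\geq n_0$, the evaluation of our class at $(n,m)$ vanishes for all large $m$.
\end{proof}

\section{Paths and signals}

In this section and the next one, $X$ is the vertex set of a graph of degree at most $\Delta\geq2$, with the graph metric. The letters $C$ and $c$ denote positive constants which depend only on $\Delta$.

\begin{definition}
A \emph{path} is a measurable map $\gamma\colon\RR\to X$ such that $d(\gamma(s),\gamma(t))\le1$ whenever $|s-t|\le2$. Let $Z$ be the space of paths, with the topology of convergence in measure on bounded intervals. The flow on $Z$ is $\Phi_t\gamma=\gamma(t+\cdot)$. A \emph{walk} is a sequence $(x_i)$ with $d(x_i,x_{i+1})\le1$.
\end{definition}

A function on $\RR$ has \emph{bandwidth} $B$ if its Fourier transform is supported in $[-B,B]$. If it is bounded, Bernstein's inequality gives $\|u'\|_\infty\le B\|u\|_\infty$.

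We fix an even function $\kappa\geq0$ of integral $1$ and bandwidth $1$, positive on $[-1,1]$, with
\[
\kappa(t)\le C\exp(-|t|^{7/8}).
\]
For instance, normalize $\prod_{j\geq1}(\sin(a_jt)/a_jt)^2$, where $a_j$ is proportional to $j^{-10/9}$ and $\sum2a_j=1$. Put $\kappa_\rho(t)=\kappa(t/\rho)/\rho$. The \emph{oscillation} of a vector-valued function on an interval is the diameter of its image.

\begin{theorem}\label{signals}
For every $\beta>0$ there are
\begin{itemize}
\item bounded continuous functions $g_1,\dots,g_l\colon Z\to\RR$, which depend only on the restriction of a path to a fixed bounded interval;
\item positive numbers $B_1,\dots,B_l$ with $\sum B_i\le\beta$;
\item positive numbers $D$, $D'$ and $\eta$,
\end{itemize}
with the following property. For $\gamma\in Z$ define the signal $u^\gamma=(u_1,\dots,u_l)$ by
\[
u_i(t)=\int\kappa_{1/B_i}(t-s)\,g_i(\Phi_s\gamma)\,ds .
\]
If $s<t$ and $d(\gamma(s),\gamma(t))\geq D$, then $u^\gamma$ has oscillation at least $\eta$ on $[s-D',t+D']$.
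\end{theorem}

\subsection{Smoothing}

Put $\lambda=2\log(2\Delta)$, so that $\sum_ye^{-\lambda d(x,y)/2}\le2$ for every $x$. Let $W$ be a large integer and let $r=W+1$. For a path $\gamma$ define
\[
F_t(y)=\frac1W\int_t^{t+W}d(y,\gamma(s))\,ds,\qquad
w_t=\big(e^{-\lambda F_t}-e^{-3\lambda r}\big)_+,
\]
\[
\mu_t=\frac1W\int_t^{t+W}\frac{w_s}{\|w_s\|_1}\,ds,\qquad
v_t=\sqrt{\mu_t}\in\ell^2(X).
\]
We have $|F_t(y)-d(y,\gamma(t))|\le r$. So $w_t\neq0$, and $v_t$ is a non-negative unit vector supported within distance $10W$ of $\gamma(t)$. Since $(\sqrt a-\sqrt b)^2\le|a-b|$,
\begin{equation}\label{holder}
\|v_t-v_s\|^2\le\|\mu_t-\mu_s\|_1\le2|t-s|/W .
\end{equation}
All this also holds for the step function $t\mapsto x_{\lfloor t\rfloor}$ of a walk. In that case we add a superscript $x$. The vector $v^x_i$ depends only on $x_i,\dots,x_{i+2W}$.

\begin{lemma}\label{round}
Let $\gamma$ be a path. Choose $\xi_i\in[i,i+1]$ uniformly and independently, and put $x_i=\gamma(\xi_i)$. Then $x$ is a walk, and for every $t$
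\[
\mathbb E\,\|v_t-v^x_{\lfloor t\rfloor}\|\le\varepsilon:=C_0W^{-1/4},
\]
where $C_0$ depends only on $\Delta$.
\end{lemma}

\begin{proof}
We have $|F^x_t(y)-F_t(y)|\le1$. The unit intervals $[i,i+1]$ contained in $[t,t+W]$ contribute to this difference independent centred terms of size at most $1/W$. The two remaining pieces contribute at most $2/W$. Hence $\mathbb E|F_t^x(y)-F_t(y)|\le CW^{-1/2}$, and
\[
\mathbb E\,\|w^x_t-w_t\|_1\le CW^{-1/2}\sum_ye^{-\lambda F_t(y)} .
\]
Now $w_t(\gamma(t))\geq\frac12e^{-\lambda r}$, while
\[
\sum_y\min\big(e^{-\lambda F_t(y)},e^{-3\lambda r}\big)
\le e^{-3\lambda r/2}\sum_ye^{-\lambda F_t(y)/2}\le2e^{-\lambda r}.
\]
Therefore $\sum_ye^{-\lambda F_t(y)}\le5\|w_t\|_1$. Normalizing and averaging in time, we get $\mathbb E\|\mu^x_t-\mu_t\|_1\le CW^{-1/2}$. Take square roots and use \eqref{holder} for $x$.
\end{proof}

The precision $\varepsilon$ tends to zero as $W\to\infty$. On the other hand, there are at most $(\Delta+1)^T$ walks of length $T$ from a given vertex, whatever $W$ is. This is the gain that we shall use.

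Let $\cN$ be the set of the vectors $v_0^x$, for all walks $x$. The supports of at most $e^{CW}$ of them contain a given vertex. Define
\[
\bar v_t=\frac{\sum_{w\in\cN}(2\varepsilon-\|v_t-w\|)_+\,w}{\sum_{w\in\cN}(2\varepsilon-\|v_t-w\|)_+}.
\]
For $W$ large the sums are finite, and the denominator is positive by Lemma \ref{round}. Thus $\bar v_t$ is a convex combination of elements of $\cN$ within $2\varepsilon$ of $v_t$. It is a continuous function of $\Phi_t\gamma|_{[0,2W]}$.

\subsection{Two random projections}

Let $n$ be a large integer, and put $\eta=\exp(-n^{3.4})$. Choose $W$ so large that $n^{10}\varepsilon\le\eta$. Put
\[
T=n^4W,\qquad k=\lceil n^{-0.2}W\rceil,\qquad k'=\lceil n^{3.8}W\rceil .
\]
By \eqref{holder} there is an absolute constant $a\in(0,1]$ with $\|(\kappa_{aW}*v)_t-v_t\|\le1/20$ for all $t$. For $n$ large, the mass of $\kappa_{aW}$ outside $[-T,T]$ is at most $\eta$. For a walk $x$ indexed by $[-T,3T]\cap\ZZ$ put
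\[
z^x_t=\int_{-T}^{2T}\kappa_{aW}(t-s)\,v^x_{\lfloor s\rfloor}\,ds,\qquad0\le t\le T .
\]

\begin{lemma}\label{LLL}
For $n$ large there are linear maps $A$ and $A'$, from the finitely supported functions on $X$ to $\RR^k$ and $\RR^{k'}$ respectively, with the following properties.
\begin{enumerate}
\item[(a)] $\|A(w-w')\|\le2n^3\sqrt W\,\|w-w'\|$ for all $w,w'\in\cN\cup\{0\}$.
\item[(b)] For every walk $x$, either all the $z^x_t$ lie within $1/20$ of one subspace of dimension at most $n$, or
$\max_t\|A(z^x_t-z^x_0)\|\geq n^4\sqrt W\,\eta$.
\item[(c)] $|\langle A'w,A'w'\rangle-\langle w,w'\rangle|\le n^{-1.1}$ whenever $w,w'\in\cN$ have supports at distance at most $n^{1.5}W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Lov\'asz local lemma \cite[Chapter 5]{AS}: finitely many events of probability at most $p$, each independent of all but $q$ of the others, can be avoided simultaneously if $4pq\le1$.

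Give $A$ independent standard Gaussian entries. We first require $\|Au\|\le n^3\sqrt W\|u\|$ for $u=\delta_y$, for $u\in\cN$, and for differences $u$ of two elements of $\cN$ whose supports meet. This implies (a). By Gaussian concentration each requirement fails with probability at most $\exp(-n^6W/8)$.

Next let $x$ be a walk for which the first alternative in (b) is false. Choose times $t_0=0,t_1,\dots,t_n$ such that each $z_{t_j}^x$, $j\geq 1$, is at distance more than $1/20$ from the span of the preceding ones. Conditionally on the restriction of $A$ to that span, $Az_{t_j}^x$ has density at most $C^k$. A ball of radius $\rho$ in $\RR^k$ has volume at most $(C\rho/\sqrt k)^k$. So the second alternative fails with probability at most
\[
(Cn^{4.1}\eta)^{nk}\le\exp(-n^{4.2}W/2).
\]
Each of these requirements involves only the columns $A\delta_y$ for $y$ in a ball of radius $CT$. So it is independent of all but $e^{CT}=\exp(Cn^4W)$ of the others. For $n$ large, any finite number of them can be satisfied. They are closed conditions which bound every column, so by compactness all of them can be satisfied.

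Give $A'$ independent centred Gaussian entries of variance $1/k'$. Require (c), and also $\|A'\delta_y\|\le2$ for all $y$. By the usual Johnson--Lindenstrauss estimate, each requirement fails with probability at most $4\exp(-cn^{-2.2}k')\le4\exp(-cn^{1.6}W)$. It is independent of all but $\exp(Cn^{1.5}W)$ of the others. We conclude in the same way.
\end{proof}

We take as the $g_i$ the coordinates of $A\bar v_0$ and of $A'\bar v_0$. The signal of a path is the pair
\[
U=\kappa_{aW}*A\bar v,\qquad U'=\kappa_T*A'\bar v .
\]
The $g_i$ are bounded by (a) and (c). The total bandwidth is
\[
\frac k{aW}+\frac{k'}T\le Cn^{-0.2},
\]
which is less than $\beta$ for $n$ large. The signal $U$ detects fast motion, and $U'$ detects slow drift.

\begin{lemma}\label{slow}
Let $n$ be large. If $U$ has oscillation less than $\eta$ on an interval $I$ of length $T$, then
\[
\operatorname{diam}\gamma(I)\le100nW,\qquad\Big\|\frac1T\int_Iv_t\,dt\Big\|^2\geq\frac1{2n}.
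\]
\end{lemma}

\begin{proof}
We may assume $I=[0,T]$. By Lemma \ref{round} there is a walk $x$ with
\[
\int_{-T}^{2T}\|v_s-v^x_{\lfloor s\rfloor}\|\,ds\le3T\varepsilon .
\]
By (a) and the definition of $\bar v$,
\[
\|A(\bar v_s-v^x_{\lfloor s\rfloor})\|\le2n^3\sqrt W\big(2\varepsilon+\|v_s-v^x_{\lfloor s\rfloor}\|\big).
\]
Since $\kappa_{aW}\le C/W$, for $t\in I$ we obtain
\[
\|U(t)-Az^x_t\|\le Cn^3\sqrt W\,(n^4\varepsilon+\eta)\le Cn^3\sqrt W\,\eta,
\]
\[
\|v_t-z^x_t\|\le\tfrac1{20}+Cn^4\varepsilon+\eta\le\tfrac1{10}.
\]
The first estimate excludes the second alternative in (b). So all $v_t$, $t\in I$, lie within $1/5$ of a subspace of dimension at most $n$. If $P$ is the orthogonal projection onto it, then $\|Pv_t\|^2\geq24/25$.

In particular there are at most $2n$ pairwise orthogonal vectors among the $v_t$. The distance from $\gamma(0)$ changes in steps of at most one. If the diameter of $\gamma(I)$ exceeded $100nW$, we would find $2n+1$ points of $\gamma(I)$ at mutual distances greater than $20W$, and the corresponding $v_t$ would have disjoint supports. This proves the first inequality.

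For the second, put $\Xi=\frac1T\int_Iv_t\otimes v_t\,dt$. Since $0\le\langle v_s,v_t\rangle\le1$,
\[
\Big(\frac{24}{25}\Big)^2\le\operatorname{tr}(P\Xi)^2\le n\|\Xi\|_{HS}^2
=\frac n{T^2}\iint_{I\times I}\langle v_s,v_t\rangle^2\le n\Big\|\frac1T\int_Iv_t\,dt\Big\|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{signals}]
Put $D=\lceil n^{1.2}W\rceil$ and $D'=nT$. Suppose that $d(\gamma(s),\gamma(t))\geq D$ and that $(U,U')$ has oscillation less than $\eta$ on $[s-D',t+D']$. Decreasing $t$, we may assume that the distance is exactly $D$. For $\tau\in\{s,t\}$ put
\[
y_\tau=\int_{|\sigma|\le n^{0.1}T}\kappa_T(\sigma)\,\bar v_{\tau-\sigma}\,d\sigma .
\]
By (c), $\|A'w\|\le2$ for $w\in\cN$. The decay of $\kappa$ therefore gives $\|A'y_\tau-U'(\tau)\|\le n^{-10}$. Hence
\begin{equation}\label{close}
\|A'y_s-A'y_t\|\le3n^{-10}.
\end{equation}

The vector $y_\tau$ is a combination of elements of $\cN$, with non-negative coefficients of sum at most $1$. By the first inequality of Lemma \ref{slow}, these elements are supported within $Cn^{1.1}W$ of $\gamma(\tau)$. So $y_s$ and $y_t$ have disjoint supports, and (c) applies to all pairs of elements which occur in them.

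All the vectors are non-negative and $\kappa\geq c$ on $[-1,1]$. So the second inequality of Lemma \ref{slow} gives $\|y_s\|^2\geq c/n$. Therefore
\[
\langle A'y_s,A'y_s-A'y_t\rangle\geq\frac cn-2n^{-1.1}.
\]
Since $\|A'y_s\|\le2$, this contradicts \eqref{close} for $n$ large.
\end{proof}

\section{Markers and control}

\subsection{From signals to markers}

Fix bandwidths $B_1,\dots,B_l$ with $\sum B_i\le\beta$, and a bound for the supremum norm. Let $\mathcal B$ be the space of tuples $u=(u_1,\dots,u_l)$ of real functions with these bandwidths and this bound. By Bernstein's inequality, $\mathcal B$ is compact in the topology of locally uniform convergence, and all derivatives are continuous in this topology. Measures on $\RR$ are given the vague topology.

\begin{proposition}\label{markers}
There is an absolute constant $c_1>0$ with the following property. Put $L=c_1/\beta$. There is a continuous map $u\mapsto\nu_u$ from $\mathcal B$ to the positive atomic measures on $\RR$, commuting with translations, such that:
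\begin{itemize}
\item $\nu_u$ has at most $32$ atoms in each interval of length $L$;
\item $\nu_u\neq0$ if $u$ is not constant.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{One function.} Let $u$ be a bounded real function of bandwidth $B$, and put $\ell=1/(10B)$. For $j\in\ZZ$ define
\[
\theta_j(t)=\min_{|s-t|\le\ell}\ \min\big(|u'(s)|-2^j,\ 2^{j+2}-|u'(s)|\big)_+,
\]
\[
\nu[u]=\sum_j\ \sum_{t\,:\,u(t)\in2^j\ell\ZZ}\theta_j(t)\,\delta_t .
\]
Suppose that $t$ is an atom of index $j$. On $[t-\ell,t+\ell]$ the function $u$ is strictly monotone and varies by less than $2^{j+3}\ell$. Every atom in this interval has index at least $j-1$, so $u$ takes there a value in $2^{j-1}\ell\ZZ$. Hence $\nu[u]$ has at most $16$ atoms in any interval of length $\ell$.

Each term of the sum over $j$ is continuous in $u$, because the level is crossed transversally wherever $\theta_j>0$. The sum converges uniformly, since $\theta_j\le2^{j+1}$ and only indices with $2^j<\|u'\|_\infty$ occur.

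Suppose that $\Lambda=\|u'\|_\infty>0$. Choose $t_0$ with $|u'(t_0)|>0.9\Lambda$, and $j$ with $\Lambda/4<2^j\le\Lambda/2$. Since $\|u''\|_\infty\le B\Lambda$, we have $|u'|>0.7\Lambda$ on $[t_0-2\ell,t_0+2\ell]$. So $\theta_j>0$ on $[t_0-\ell,t_0+\ell]$, and $u$ meets $2^j\ell\ZZ$ there. Hence $\nu[u]\neq0$.

\emph{Several functions.} For $u\in\mathcal B$ put $\nu=\sum_i\nu[u_i]$. Its atoms have uniformly bounded weights. An interval of length $S$ contains at most $160\beta S+16l$ of them. So there is an interval of length $b=1/(200\beta)$ without atoms. Put
\[
h(t)=\big(1-(2t/b)^2\big)\kappa_\rho(t),
\]
where $\rho$ is a fixed small multiple of $b$, chosen so that $\int h>0$. The functions $p=\kappa_\rho*\nu$ and $q=h*\nu$ have bandwidth $1/\rho$. They are uniformly bounded and depend continuously on $u$.

Suppose that both are constant. From $\kappa_\rho*q=h*p$ we get $q=p\int h$. Since $h(t)\le0$ for $|t|\geq b/2$, evaluation at the centre of the empty interval gives $q\le0$. So $p=0$, hence $\nu=0$, and $u$ is constant.

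Thus $\nu_u=\nu[p]+\nu[q]$ has the required properties, with $L=\rho/10$.
\end{proof}

\subsection{Slow labels}

\begin{proposition}\label{labels}
Put $N=33(\Delta+1)$. For every $n$ there is $N_n$ such that, for every $m$, there is a continuous map $f=(f^1,f^2)$ from $Z$ to the labels of type $(N,N_n)$ with the following properties.
\begin{enumerate}
\item The label $f(\gamma)$ is supported within a bounded distance of $\gamma(0)$.
\item For $|t|\le2$,
\[
\|f^1(\Phi_t\gamma)-f^1(\gamma)\|_\infty\le1/n,\qquad
\|f^2(\Phi_t\gamma)-f^2(\gamma)\|_\infty\le2/m .
\]
\item For every $\delta>0$ there is $S$ such that any two paths which agree almost everywhere on $[-S,S]$ have labels within $\delta$ of each other.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\beta$ so that $L=c_1/\beta\geq4n$, and apply Theorem \ref{signals}. The signals $u^\gamma$ lie in a space $\mathcal B$ as above. Let $V$ bound the cardinality of the balls of radius $D$, and put $N_n=2V$. For an interval $I$, let $o_I(\gamma)$ be the probability distribution of $\gamma(t)$ for $t$ uniform in $I$. Define
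\[
f^2(\gamma)=\big(o_{[0,m]}(\gamma)-1/N_n\big)_+ .
\]
Its support has at most $N_n$ points, and it satisfies (1)--(3). If $\gamma([0,m])$ has diameter less than $D$, then $\|f^2(\gamma)\|_\infty\geq1/N_n$.

If the diameter is at least $D$, then $u^\gamma$ lies in the compact set $\mathcal K\subset\mathcal B$ of the tuples with oscillation at least $\eta$ on $[-D',m+D']$. The measures $\nu_u$ are non-zero on $\mathcal K$. So, after multiplying all $\nu_u$ by one constant, there is $T_0$ such that
\[
H(u):=\int(1-|t|/T_0)_+\,d\nu_u(t)\geq2\qquad\text{for }u\in\mathcal K .
\]
Put
\[
\chi(u)=\max_{|s|\le L}\ (1-|s|/L)\,\min\big(1,(H(u(s+\cdot))-1)_+\big).
\]
This function is continuous, equals $1$ on $\mathcal K$, and is $1/L$-Lipschitz along translations. Where it is positive, $\nu_u$ has mass greater than $1$ in $[-T_0-L,T_0+L]$. For such $u$ and for $s<-T_0-L$ define
\[
\tau_u(s)=s+\int_s^\infty\big(1-\nu_u((s,t])\big)_+\,dt\ \in[s,T_0+L].
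\]
This is the mean position of the first unit of mass after $s$. It is constant between consecutive atoms, and it commutes with translations. So it takes at most $33$ values on $J=[-T_0-3L,-T_0-2L]$. By dominated convergence, $u\mapsto\tau_u\in L^1(J)$ is continuous on $\{\chi>0\}$. For $u=u^\gamma$ define
\[
f^1(\gamma)=\frac{\chi(u)}L\int_Jo_{[\tau_u(s),\,\tau_u(s)+1]}(\gamma)\,ds ,
\]
and let this be zero when $\chi(u)=0$.

The occupation measure of a unit interval is supported on at most $\Delta+1$ points. So $|\supp f^1(\gamma)|\le N$, and $\|f^1(\gamma)\|_\infty\geq1/N$ when $u^\gamma\in\mathcal K$. Thus $f$ is of type $(N,N_n)$. It is continuous and satisfies (1).

Replacing $\gamma$ by $\Phi_t\gamma$ changes $\chi$ by at most $|t|/L$, and replaces $J$ by $J+t$ in the integral. So $f^1$ changes by at most $2|t|/L$. This gives (2).

Finally, if two paths agree on a long interval around $0$, their signals are close in $\mathcal B$, uniformly in the paths. The function $\chi$ is uniformly continuous on $\mathcal B$, and $u\mapsto\tau_u$ is uniformly continuous on the compact set $\{\chi\geq\delta/4\}$. Moreover $o_{[\tau,\tau+1]}(\gamma)$ is $1$-Lipschitz in $\tau$. This gives (3).
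\end{proof}

\section{Transfers}

Now $X$ is again a metric space of bounded geometry.

\subsection{The spaces of histories}

Sizes of maps between free abelian groups with labelled bases are defined as in Section 1.

\begin{lemma}\label{complexes}
For every $r>0$ there are constants $C,N,N_1,N_2,\dots$ such that, for all $n,m$, the following data exist.
\begin{itemize}
\item For each $x\in X$, a finite based free chain complex $C_x$, with an augmentation $C_x\to\ZZ$ which is a chain equivalence. The lengths of the $C_x$ are uniformly bounded.
\item Labels of type $(N,N_n)$ on the basis of $C_x$, supported within a uniformly bounded distance of $x$.
\item For $d(x,y)\le2r$, augmentation preserving chain maps $\phi_{xy}\colon C_y\to C_x$.
\item Chain homotopies $\phi_{xx}\simeq1$, and $\phi_{xy}\phi_{yz}\simeq\phi_{xz}$ whenever $d(x,y),d(y,z)\le r$.
\end{itemize}
The differentials, the maps and the homotopies all satisfy $s^1\le C/n$ and $s^2\le C/m$.
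\end{lemma}

\begin{proof}
Join two points of $X$ by an edge if their distance is at most $8r$. This graph has bounded degree. Let $f$ be given by Proposition \ref{labels}. Put $\delta=1/(nm)$, choose $S$ as in part (3) of that proposition, and let $T\geq S+2$ be an integer.

A \emph{history} at $x$ is given by points $x_0=x,x_1,\dots,x_l$ and times $1\le t_1\le\dots\le t_l$ such that
\[
d(x_{i-1},x_i)\le2r,\qquad t_{i+2}\geq t_i+1 .
\]
It determines the step function which equals $x$ before $t_1$ and jumps to $x_i$ at time $t_i$. This is a path in the graph. Let $K_x$ be the space of the restrictions of these paths to $[0,2T]$, modulo null sets.

The space $K_x$ is the image of finitely many compact polytopes of dimension at most $4T+2$. Its points are separated by finitely many moments $\int_0^{2T}t^j1_{\gamma(t)=y}\,dt$. Indeed, a non-zero step function with at most $q$ jumps is not orthogonal to all polynomials of degree at most $q$. The moments are polynomial on each polytope. So $K_x$ is homeomorphic to a compact semialgebraic set of dimension at most $4T+2$, and it can be triangulated.

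The delays $\gamma\mapsto\gamma(\cdot-s)$, for $0\le s\le2T$, contract $K_x$ to a point. For $d(x,y)\le2r$ define $\varphi_{xy}\colon K_y\to K_x$ by
\[
\varphi_{xy}\gamma(t)=\begin{cases}x,&t<1,\\ \gamma(t-1),&t\geq1.\end{cases}
\]
The delays by $s\in[0,1]$ give a homotopy $1\simeq\varphi_{xx}$. For $\gamma\in K_z$ and $s\in[0,1]$, consider the path which equals $x$ before time $1$, equals $y$ on $[1,1+s)$, and equals $\gamma(t-1-s)$ afterwards. It is a history at $x$, and this gives a homotopy $\varphi_{xz}\simeq\varphi_{xy}\varphi_{yz}$.

For each point of $K_x$ choose a history $\gamma$ which represents it, and give it the label $f(\Phi_T\gamma)$. Every point on the track of $\gamma$ under one of the last two homotopies agrees on $[2,2T]$ with a delay of $\gamma$ by at most $2$. By parts (2) and (3) of Proposition \ref{labels}, the two components of the label change along these tracks by at most $C/n$ and $C/m$.

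A convergent sequence in $K_x$ has a subsequence whose chosen histories, with the jumps after time $2T$ omitted, converge to a history representing the limit. So, by (3) and the continuity of $f$, each point of $K_x$ has a neighbourhood on which the label varies by at most $C\delta$. Triangulate $K_x$ so finely that each closed simplex lies in such a neighbourhood. Let $C_x$ be the simplicial chain complex, and label each simplex by the label of its barycentre.

Finally apply cellular approximation, first to the maps and then, relative to the ends, to the homotopies. It moves each cell only within the smallest subcomplex containing its image. So it adds at most $C\delta$ to the estimates.
\end{proof}

Fix these data. For an object $B=(A_\iota)$ of $\cO$ let
\[
\hat B=(A_\iota\otimes C_{x_\iota}),
\]
where all the summands of $A_\iota\otimes C_{x_\iota}$ have position $u_\iota$. This is a finite chain complex of labelled objects. For a morphism $a$ of propagation at most $r$ put
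\[
\hat a=(a_{\iota\iota'}\otimes\phi_{x_\iota x_{\iota'}}).
\]
Call a map \emph{small} if $s^1\le C/n$ and $s^2\le C/m$, with $C$ independent of $n$ and $m$.

If $a$ is invertible, and both $a$ and $b=a^{-1}$ have propagation at most $r$, there are small homotopies
\[
\hat b\hat a\simeq\Big(\sum_{\iota'}b_{\iota\iota'}a_{\iota'\iota''}\otimes\phi_{x_\iota x_{\iota''}}\Big)
=(1\otimes\phi_{x_\iota x_\iota})\simeq1,
\]
and similarly $\hat a\hat b\simeq1$. The cone of a chain equivalence has a contraction given by a universal formula in the equivalence, its inverse and the two homotopies. The formula does not depend on the length of the complexes. Hence
\begin{equation}\label{cone}
\text{the cone of $\hat a$ has a small chain contraction $\Gamma$.}
\end{equation}

\subsection{K-theory}

\begin{proof}[Proof of Theorem \ref{vanish} for K-theory]
Let $a$ be an automorphism of $B$. Choose $r$ which bounds the propagation of $a$ and $a^{-1}$. In \eqref{cone} replace $\Gamma$ by $\Gamma d\Gamma$, so that $\Gamma^2=0$ and $(d+\Gamma)^2=1$.

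The odd and the even part of the cone are both the sum of all the chain objects of $\hat B$. So $d+\Gamma$ gives a small automorphism of this sum, with small inverse. Its class is the torsion of the self-equivalence $\hat a$; see \cite{R3}. The sign ambiguities in this definition have propagation zero, so they vanish by Remark \ref{swindle}.

The augmentation $\hat B\to B$ intertwines $\hat a$ with $a$, and its kernel is contractible. Torsion is additive, and it vanishes for a self-map of a contractible complex. So the torsion of $\hat a$ is $[a]$. Proposition \ref{squeeze} now gives $[a]=0$, and Remark \ref{shift} gives the lower degrees.
\end{proof}

\subsection{L-theory}

We replace $C_x$ by the multiplicative hyperbolic complex of \cite{BL}, namely
\[
D_x=\operatorname{Hom}(C_x,C_x),\qquad\langle\alpha,\alpha'\rangle=\str(\alpha\alpha'),
\]
where $\str$ is the supertrace. We label an elementary matrix by the average of the labels of its row and its column. These labels are of type $(2N,2N_n)$. The pairing identifies $D_x$ with its dual, and this identification has size zero. Put
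\[
\Psi_{xy}(\alpha)=\phi_{xy}\,\alpha\,\phi_{yx}.
\]
The maps $\Psi_{xy}$ are small, and there are small homotopies $\Psi_{xx}\simeq1$ and $\Psi_{xy}\Psi_{yz}\simeq\Psi_{xz}$. The adjoint of $\Psi_{xy}$ is $\Psi_{yx}$. The identity $1\in D_x$ is a cycle which generates the homology, and the Lefschetz formula gives
\begin{equation}\label{lef}
\langle1,\Psi_{xy}1\rangle=\str(\phi_{xy}\phi_{yx})=1 .
\end{equation}
From now on hats refer to $D_x$ and $\Psi_{xy}$. Statement \eqref{cone} remains true.

\begin{proof}[Proof of Theorem \ref{vanish} for L-theory]
We already know that $K_j(\cO)=0$ for $j\le0$. By the Rothenberg sequences, every class in $L^{\langle-\infty\rangle}_0(\cO)$ is represented by a quadratic form $\psi\colon B\to B^*$ with $\vartheta=\psi+\psi^*$ invertible. Choose $r$ which bounds the propagation of $\psi$ and $\vartheta^{-1}$. Put $P=\hat B$. Then $\hat\psi$ is a chain map from $P$ to its dual, and in degree zero $\hat\psi_0+\hat\psi_0^*=\hat\vartheta_0$.

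We now use the instant surgery obstruction of \cite{R2}, which involves only the middle degrees. On $Y=P_0\oplus P_{-1}^*$ consider the quadratic form and its symmetrization
\[
Q=\begin{pmatrix}\hat\psi_0&0\\ d&0\end{pmatrix},\qquad
\theta=Q+Q^*=\begin{pmatrix}\hat\vartheta_0&d^*\\ d&0\end{pmatrix}.
\]
Up to signs on the summands, $\theta$ is a differential of the cone of $\hat\vartheta$. By \eqref{cone} there is a small map $\Gamma\colon Y^*\to Y$ with $\theta\Gamma\theta=\theta$. So $p=\Gamma\theta$ is a small idempotent. The form $p^*Qp$ on its image has symmetrization $\theta$, with the small inverse $p\Gamma p^*$.

It remains to identify the class of this form. The complex $D_x$ is the sum of $\ZZ\cdot1$ and a contractible complex, which splits into elementary ones. Hence
\[
P_0=B\oplus E\oplus E',\qquad P_{-1}=E'\oplus E'' ,
\]
where $E$ consists of the boundaries, $B\oplus E$ consists of the cycles, and $d$ is the identity on $E'$. Boundaries pair to zero with cycles. So, by \eqref{lef}, the restriction of $\hat\psi_0$ to $B\oplus E$ is $\psi\oplus0$.

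The terms of $\hat\psi_0$ which involve $E'$ are absorbed by a triangular change of the $E'^*$-coordinate of $Y$. Thus $(Y,Q)$ is isomorphic, as a quadratic form, to the orthogonal sum of $(B,\psi)$, the hyperbolic form on $E'\oplus E'^*$, and the zero form on $E\oplus E''^*$. Since $p=\Gamma\theta$ and $\theta p=\theta$, the image of $p$ is a complement to the last summand. So $p^*Qp$ represents the class of $\psi$.

Proposition \ref{squeeze} shows that this class is zero, and Remark \ref{shift} completes the proof. This also proves Theorem \ref{A}.
\end{proof}

\begin{remark}
We have no bound, uniform in $n$ and $m$, for the Hilbert space norms of the transferred maps. This is why the argument does not apply to Roe algebras, where the conclusion would be false.
\end{remark}

\section{Rigidity}

\subsection{Uniformly contractible manifolds}

\begin{proof}[Proof of Theorem \ref{B}]
Let $n=\dim N$ and let $X\subset N$ be a maximal $1$-separated subset. By uniform contractibility, the locally finite homology of $N$ maps isomorphically to the colimit of that of the complexes $P_r(X)$; see \cite[\S3]{HR}. Since $N$ is a contractible manifold, $H^{lf}_*(N;\ZZ)$ is a copy of $\ZZ$ in degree $n$. Theorem \ref{A} gives
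\[
K_j(\cC(X))=0\quad\text{for } j\le1,\qquad L_{n+1}(\cC(X))\cong L_1(\ZZ)=0 ,
\]
where the decoration is immaterial because of the first equality. Moreover $[N,G/\mathrm{Top}]$ is a point. By the bounded surgery exact sequence and the bounded $h$-cobordism theorem \cite{FP}, the bounded structure set of $N$ is a point. This is the deduction used in \cite{GTY}.
\end{proof}

\subsection{Adiabatic metrics}

Let $(M,\mathcal F)$ be a closed foliated manifold of codimension $q$. Fix a metric $g_{\mathcal F}\oplus g_\perp$ and put
\[
g_k=g_{\mathcal F}\oplus k^2g_\perp,\qquad k=1,2,\dots .
\]
Let $X_k$ be a maximal $1$-separated subset of $(M,g_k)$. Let $X=\bigsqcup_kX_k$, with infinite distance between different pieces.

\begin{lemma}\label{adiabatic}\leavevmode
\begin{enumerate}
\item The space $X$ has bounded geometry.
\item If a homotopy of a compact space in $M$ moves points along leaves, then the $g_k$-diameters of its tracks are bounded independently of $k$.
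\item Suppose that the leaves are contractible. For every $r$ there are $R$ and $k_0$ such that, for $k\geq k_0$, each $r$-ball of $g_k$ contracts in the concentric $R$-ball. If the leaves are only simply connected, the same holds for loops in the $r$-ball.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a finite atlas of relatively compact foliation charts $(y,z)$. In each chart $g_k$ is bi-Lipschitz to $dy^2+k^2dz^2$, with constants independent of $k$. So balls of a fixed small radius are uniformly bi-Lipschitz to Euclidean ones. Since $g_k$ is a length metric, this gives (1). For (2), cut the homotopy into finitely many pieces whose tracks lie in plaques.

For (3), fix $x\in M$. Let $K_0$ be the closed ball of radius $2r+1$ around $x$ in its leaf. Choose a compact connected domain $K$ in the leaf, containing $K_0$ in its interior, in which $K_0$ contracts. In the simply connected case, ask this only of the loops in $K_0$. The leaf has no holonomy, so the inclusion of $K$ extends to a foliated embedding $K\times D^q\to M$. We may assume that the metrics on the slices $K\times\{z\}$ differ by a factor of at most $2$.

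Consider a path of $g_k$-length at most $r$, starting at a point $(y,z)$ close to $(x,0)$. Its $D^q$-component has length at most $C/k$, and its $K$-component has length at most $2r+C/k$, with $C$ independent of $k$. So for $k$ large the $r$-ball around $(y,z)$ lies in $K_0\times B(z,C/k)$. We can contract it, or its loops, in $K\times B(z,C/k)$. The $g_k$-diameter of this set is bounded independently of $k$. Compactness of $M$ gives uniform $R$ and $k_0$.
\end{proof}

\subsection{Leafwise homotopy equivalences}

For a complex $P$ with a map to $B\pi$, let $\mathbb S_*(P)$ be the relative groups of the ordinary assembly map:
\[
H_{n+1}(P;\LL)\to L^s_{n+1}(\ZZ\pi)\to\mathbb S_{n+1}(P)\to H_n(P;\LL)\to L^s_n(\ZZ\pi).
\]
We use the following results of Ranicki \cite[\S18, \S25, Appendix C]{R1}.
\begin{itemize}
\item The groups $H_*(P;\LL)$ are the cobordism groups of locally Poincar\'e quadratic complexes over $P$, and likewise for locally finite homology. Both the ordinary and the bounded assembly map are given by forgetting the local structure.
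\item A simple homotopy equivalence $f\colon M'\to M$ of closed oriented $n$-manifolds has a structure invariant $s(f)\in\mathbb S_{n+1}(M)$. It is represented by the quadratic kernel of $f$, dissected over any triangulation of $M$; the assembly of this kernel is contractible.
\item For $n\geq5$, if $s(f)=0$ then $f$ is homotopic to a homeomorphism.
\end{itemize}
The last statement is usually given for the $1$-connective cover $\LL\langle1\rangle$. It holds for $\LL$ too, because $H_{n+1}(M;\LL/\LL\langle1\rangle)=0$.

\begin{proof}[Proof of Theorem \ref{C}]
Put
\[
\cC^\infty=\colim_{k_0}\ \cC\Big(\bigsqcup_{k\geq k_0}X_k\Big).
\]
Theorem \ref{A} passes to this colimit. The sources of the assembly maps become the colimits over $r$ of
\[
\prod_kH_*(P_r(X_k);-)\Big/\bigoplus_kH_*(P_r(X_k);-).
\]
By Lemma \ref{adiabatic}(3), loops of any fixed $g_k$-length are null-homotopic in $M$ for $k$ large. So, for fixed $r$ and large $k$, there are maps $P_r(X_k)\to B\pi$. These are compatible with the maps $M\to P_r(X_k)$ given by partitions of unity. For the same reason a morphism of $\cC^\infty$ lifts, for large $k$, to a matrix over $\ZZ\pi$. The lifts respect compositions and duals, and they carry bounded assembly to ordinary assembly.

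\emph{Step 1: every isomorphism of $\cC^\infty$ is simple over $\ZZ\pi$ for large $k$.} An invertible matrix has a non-zero term in the expansion of its determinant. So there is a bijection of the bases which has bounded propagation, and it lifts to a monomial matrix with entries in $\pi$. Composing with it, we may assume that we have an automorphism.

By Theorem \ref{A}, its class is assembled from the groups $H_1(P_r(X_k);\mathbb K)$. So its lift lies in the image of $H_1(B\pi;\mathbb K)\to K_1(\ZZ\pi)$. This image consists of the trivial units, which proves the claim.

For each $k$ choose triangulations of $M$ and $M'$ whose simplices have $g_k$-diameter at most $1$, measured through $f$ on $M'$. By Lemma \ref{adiabatic}(2), the map $f$ induces a chain equivalence over $\cC^\infty$. Apply Step 1 to the isomorphism $d+\Gamma$ between the odd and the even part of its cone. It follows that $f$ is simple.

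\emph{Step 2: the structure invariant.} By Theorem \ref{A}, the negative K-groups of $\cC^\infty$ vanish, and $K_0$ of its idempotent completion is generated by free objects. So $L^h_*(\cC^\infty)=L^{\langle-\infty\rangle}_*(\cC^\infty)$. Applying Theorem \ref{A} again, we see that the relative groups of the bounded assembly map into $L^h_*(\cC^\infty)$ vanish.

By Step 1, Poincar\'e complexes and cobordisms over $\cC^\infty$ lift to simple ones over $\ZZ\pi$. Hence these relative groups map to
\begin{equation}\label{target}
\colim_r\ \prod_k\mathbb S_*(P_r(X_k))\Big/\bigoplus_k\mathbb S_*(P_r(X_k)).
\end{equation}

For each $k$, dissect the quadratic kernel of $f$ over a triangulation of $M$ of small $g_k$-mesh. Push it forward by a simplicial approximation of $M\to P_r(X_k)$, for a fixed large $r$. The resulting family is locally Poincar\'e. By Lemma \ref{adiabatic}(2) it is contractible over $\cC^\infty$. So it defines an element of the relative group of bounded assembly. Its image in \eqref{target} is the family of the images of $s(f)$.

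Since the relative group is zero, there is $r$ such that
\[
s(f)\longmapsto0\in\mathbb S_{n+1}(P_r(X_k))\qquad\text{for all large }k .
\]
Composing with $P_r(X_k)\to B\pi$ completes the proof of (1).

\emph{Step 3: contractible leaves.} The complexes $P_r(X_k)$ have uniformly bounded dimension. By Lemma \ref{adiabatic}(3), for large $k$ we can extend the inclusion $X_k\subset M$, one skeleton at a time, to a map $P_r(X_k)\to M$. It sends each simplex to a set of uniformly bounded $g_k$-diameter.

The composition $M\to P_r(X_k)\to M$ is at uniformly bounded distance from the identity. The same induction, over a fine triangulation of $M$, shows that it is homotopic to the identity for large $k$. So $\mathbb S_{n+1}(M)\to\mathbb S_{n+1}(P_r(X_k))$ is injective. Hence $s(f)=0$, and $f$ is homotopic to a homeomorphism.
\end{proof}

\begin{remark}
Suppose that the leaves are contractible and $n\geq5$. Then every secondary invariant of $f$ which depends only on its class in the topological structure set of $M$ vanishes. By \cite{Z2}, this applies, after inverting $2$, to the $\varrho$-class of Piazza and Schick \cite{PS}, which corresponds in \cite{Z} to the Poincar\'e groupoid of $M$. We do not know whether the $\varrho$-class attached in \cite{Z} to the groupoid of the foliation itself always vanishes in this situation.
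\end{remark}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{AS} N.~Alon and J.~H. Spencer. \emph{The probabilistic method}. Wiley, fourth edition, 2016.

\bibitem{BL} A.~Bartels and W.~L\"uck. The Borel conjecture for hyperbolic and CAT(0)-groups. \emph{Ann. of Math. (2)}, 175:631--689, 2012.

\bibitem{BLR} A.~Bartels, W.~L\"uck and H.~Reich. The K-theoretic Farrell--Jones conjecture for hyperbolic groups. \emph{Invent. Math.}, 172:29--70, 2008.

\bibitem{BC} P.~Baum and A.~Connes. Leafwise homotopy equivalence and rational Pontrjagin classes. In \emph{Foliations (Tokyo, 1983)}, Adv. Stud. Pure Math. 5, 1985.

\bibitem{Ca} G.~Carlsson. On the algebraic K-theory of infinite product categories. \emph{K-Theory}, 9:305--322, 1995.

\bibitem{CP} G.~Carlsson and E.~K. Pedersen. Controlled algebra and the Novikov conjectures for K- and L-theory. \emph{Topology}, 34:731--758, 1995.

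\bibitem{CFY} S.~Chang, S.~Ferry and G.~Yu. Bounded rigidity of manifolds and asymptotic dimension growth. \emph{J. K-Theory}, 1:129--144, 2008.

\bibitem{DFW} A.~N. Dranishnikov, S.~Ferry and S.~Weinberger. Large Riemannian manifolds which are flexible. \emph{Ann. of Math. (2)}, 157:919--938, 2003.

\bibitem{FJ} F.~T. Farrell and L.~E. Jones. K-theory and dynamics. I. \emph{Ann. of Math. (2)}, 124:531--569, 1986.

\bibitem{FP} S.~Ferry and E.~K. Pedersen. Epsilon surgery theory. In \emph{Novikov conjectures, index theorems and rigidity, Vol.~2}, London Math. Soc. Lecture Note Ser. 227, 1995.

\bibitem{Gr} M.~Gromov. Volume and bounded cohomology. \emph{Publ. Math. IH\'ES}, 56:5--99, 1982.

\bibitem{GTY} E.~Guentner, R.~Tessera and G.~Yu. A notion of geometric complexity and its application to topological rigidity. \emph{Invent. Math.}, 189:315--357, 2012.

\bibitem{GT} Y.~Gutman and M.~Tsukamoto. Embedding minimal dynamical systems into Hilbert cubes. \emph{Invent. Math.}, 221:113--166, 2020.

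\bibitem{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis. Counterexamples to the Baum--Connes conjecture. \emph{Geom. Funct. Anal.}, 12:330--354, 2002.

\bibitem{HR} N.~Higson and J.~Roe. On the coarse Baum--Connes conjecture. In \emph{Novikov conjectures, index theorems and rigidity, Vol.~2}, London Math. Soc. Lecture Note Ser. 227, 1995.

\bibitem{KR} D.~Kasprowski and H.~R\"uping. Long and thin covers for flow spaces. arXiv:1502.05001.

\bibitem{Li} E.~Lindenstrauss. Mean dimension, small entropy factors and an embedding theorem. \emph{Publ. Math. IH\'ES}, 89:227--262, 1999.

\bibitem{OA} OpenAI. The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture. Preprint, 2026.

\bibitem{PW} E.~K. Pedersen and C.~Weibel. K-theory homology of spaces. In \emph{Algebraic topology (Arcata, 1986)}, Lecture Notes in Math. 1370, 1989.

\bibitem{PS} P.~Piazza and T.~Schick. The surgery exact sequence, K-theory and the signature operator. \emph{Ann. K-Theory}, 1:109--154, 2016.

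\bibitem{R2} A.~Ranicki. The algebraic theory of surgery. I. Foundations. \emph{Proc. London Math. Soc. (3)}, 40:87--192, 1980.

\bibitem{R3} A.~Ranicki. The algebraic theory of torsion. I. Foundations. In \emph{Algebraic and geometric topology}, Lecture Notes in Math. 1126, 1985.

\bibitem{R1} A.~Ranicki. \emph{Algebraic L-theory and topological manifolds}. Cambridge Tracts in Mathematics 102, 1992.

\bibitem{Roe} J.~Roe. From foliations to coarse geometry and back. In \emph{Analysis and geometry in foliated manifolds (Santiago de Compostela, 1994)}, World Scientific, 1995.

\bibitem{TTY} M.~Tsukamoto, M.~Tsutaya and M.~Yoshinaga. $G$-index, topological dynamics and the marker property. \emph{Israel J. Math.}, 251:737--764, 2022.

\bibitem{WW} M.~Weiss and B.~Williams. Pro-excisive functors. In \emph{Novikov conjectures, index theorems and rigidity, Vol.~2}, London Math. Soc. Lecture Note Ser. 227, 1995.

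\bibitem{Z2} V.~F. Zenobi. Mapping the surgery exact sequence for topological manifolds to analysis. \emph{J. Topol. Anal.}, 9:329--361, 2017.

\bibitem{Z} V.~F. Zenobi. Adiabatic groupoid and secondary invariants in K-theory. \emph{Adv. Math.}, 347:940--1001, 2019.

\end{thebibliography}
\end{document}
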